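\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\les}{\lesssim}

\begin{document}
\title[Quantum Boltzmann equation with large data]{Large-data global smooth solutions of the quantum Boltzmann equation for fermions without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous quantum Boltzmann equation for fermions in a three-dimensional periodic box, with the weak-coupling kernel of the potential $|x|^{-p}$, $1<p<3/2$. No angular cutoff is made. We prove that every Schwartz datum with values in $(0,1)$ generates a unique global smooth solution. The datum need not be small or close to equilibrium, and no bound on the solution is assumed.
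\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The kinetic equation of a quantum gas was written down by Nordheim \cite{No} and by Uehling and Uhlenbeck \cite{UU}. In the weak-coupling limit its kernel is determined by the Fourier transform of the pair potential $\phi$, see \cite{ESY,BPCE}. For fermions in the box $\T^3=\R^3/\mathbb Z^3$ the Cauchy problem reads
\begin{equation}\label{eq}
\pa_tf+v\cdot\nabla_xf=Q(f),\quad t>0,\ x\in\T^3,\ v\in\R^3;\qquad f|_{t=0}=f_0,
\end{equation}
where
\begin{gather*}
Q(f)=\int_{\R^3\times\mathbb S^2}B\,\big[f'f_*'(1-f)(1-f_*)-ff_*(1-f')(1-f_*')\big]\,d\sigma\,dv_*,\\
B=|v-v_*|\big(\hat\phi(|v-v'|)-\hat\phi(|v-v_*'|)\big)^2 .
\end{gather*}
As usual $f',f_*,f_*'$ are the values of $f$ at $v',v_*,v_*'$, and $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. The exclusion principle gives $0\le f\le1$. The equation for bosons is obtained by reversing the signs in the Pauli factors and between the two terms $\hat\phi$.

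We ask whether large smooth data remain smooth for all time when $\phi$ is an inverse power law.

\subsection{Existing results}
Inverse power laws were treated by Zhou \cite{Zh}. For bosons and $1<p<2$ he proved global well-posedness on $\T^3$ for small perturbations of an equilibrium of high temperature. Other perturbative theories, all with angular cutoff, are developed in \cite{JXZ,OW,Li}.

For fermions with large data, Dolbeault \cite{Do} proved existence and uniqueness when $B$ is integrable over $\R^3\times\mathbb S^2$. For more general kernels, global weak solutions were constructed by Lions \cite{Lions}, Alexandre \cite{Al} and Lu \cite{Lu}. The last two works allow an angular singularity, and give neither uniqueness nor regularity. For the spatially homogeneous problem see \cite{AP} and its references.

For the classical non-cutoff equation with large data, regularity is known conditionally. Imbert and Silvestre \cite{IS1,IS2} assume pointwise bounds on the hydrodynamic quantities. Golding, Henderson and Silvestre \cite{GHS} assume a weighted $L^\infty$ bound instead.

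The closest earlier result is that of Golding and Henderson \cite{GH}. They construct global classical solutions with large data for the inhomogeneous Landau--Fermi--Dirac equation with Coulomb potential, a local equation that corresponds to the endpoint $p=1$. To our knowledge there is no such theorem for a three-dimensional inhomogeneous Boltzmann equation with a non-cutoff power law kernel.

\subsection{Potential function and Boltzmann kernel}
Let $\phi(x)=|x|^{-p}$, so that $\hat\phi(\xi)=c_p|\xi|^{p-3}$, and set
\[
s=2-p,\qquad \gamma=2p-5=-1-2s .
\]
For small deflection angles $\theta$ we have $B\sim|v-v_*|^\gamma\theta^{-2-2s}$, which is not integrable on the sphere. Throughout the article
\[
1<p<\tfrac32,\qquad\text{that is,}\qquad \tfrac12<s<1,\quad -3<\gamma<-2 .
\]

Put $a=v'-v$ and $b=v_*'-v$. Then $v_*=v+a+b$, $a\cdot b=0$, and $|v-v_*|\,d\sigma dv_*=4\delta(a\cdot b)\,da\,db$. The integrand is symmetric in $a$ and $b$, so we may restrict it to $|a|\le|b|$. Up to a positive constant, which plays no role and is dropped, $B\,d\sigma dv_*$ becomes
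\[
d\Sigma=|a|^{-2-2s}\,m(|a|/|b|)\,\delta(a\cdot b)\,da\,db,\qquad m(t)=(1-t^{1+s})_+^2 .
\]
For an interval $I$ we write $Q_I$ for the part of $Q$ with $|a|\in I$. By definition $Q=\lim_{\eps\to0}Q_{[\eps,\infty)}$.

\subsection{Main result}
Let $X=\{f:\jv^5f\in H^{12}(\T^3\times\R^3)\}$. A \emph{solution} on $[0,T]$ is a function $f\in L^\infty([0,T];X)$ that is $C^1$ in $(t,x,v)$, takes values in $[0,1]$ and satisfies \eqref{eq}. Let $\mathcal S$ be the space of smooth functions on $\T^3\times\R^3$ whose derivatives all decay rapidly in $v$.

\begin{thm}\label{main}
Let $1<p<3/2$. Let $f_0\in\mathcal S$ satisfy $0<f_0<1$ everywhere. Then \eqref{eq} has a unique global solution. It belongs to $C^\infty([0,\infty);\mathcal S)$, satisfies $0<f<1$, and conserves mass, momentum and energy.
\end{thm}

\subsection{Feature of our result}
The Pauli bound does not by itself control the dynamics. At speed $V$ it allows a collision frequency of order $V^{3+\gamma}$. This is bounded in the Coulomb case $\gamma=-3$, but not for $p>1$. One must therefore rule out small regions of space filled with fast particles, and we use the transport term for this.

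The diffusion in $v$ degenerates both at vacuum and at saturation. Neither can be excluded before the decay of $f$ is known. We prove the decay without any lower bound on the ellipticity.

Finally, the cubic terms of $Q$ contain an antisymmetric kernel that is pointwise as singular as the diffusion. The regularity theory of \cite{IS1,IS2} does not apply to it directly.

\subsection{Possible improvements}
We do not treat $3/2\le p<2$. The restriction $s>1/2$ is essential in our proofs of Propositions \ref{moments} and \ref{DG}. We also leave open data that touch $0$ or $1$, and the behavior as $t\to\infty$. The proof relies on the fermionic sign and gives no result for bosons.

\subsection{Strategy of proof}
\emph{Entropy identity.} If the collision partners are frozen, $Q$ is the generator of an exclusion process. Its flux is monotone, as in Kruzhkov's theory \cite{Kr}, so it dissipates every convex function of $f$. Lemma \ref{identity} is a weighted form of this fact.

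\emph{Moments.} We bound the density of fast particles in $L^2_{t,x}$ by Serre's compensated integrability \cite{Se}, which needs only the balance of mass and momentum. Starting from the energy, we then gain velocity moments one step at a time. The use of dispersion to propagate moments goes back to Lions and Perthame \cite{LP}.

\emph{Pointwise bounds.} We run a De Giorgi iteration, as in \cite{GIMV,IS1}, with Serre's inequality in place of velocity averaging. Near vacuum all error terms are small. Near saturation we show that jumps of size $\eps$ still occur at rate $\eps^{1-2s}$, which is unbounded for $s>1/2$. The iteration gives rapid decay. Combined with a logarithmic estimate in the style of Moser \cite{Mo}, it also excludes vacuum.

\emph{Regularity.} The antisymmetric kernel is a difference of Radon transforms. It is therefore subcritical in a Morrey norm, and we can compare $f$ with a solution for a symmetric kernel, to which \cite{IS1} applies. Higher regularity follows by iterating on increments, as in \cite{CC,IS2}. No Schauder estimate is needed.

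\subsection{Notations}
We write $\jv=(1+|v|^2)^{1/2}$, $\rho=\int f\,dv$ and $\rho_V=\int_{|v|\ge V}f\,dv$. A prime always denotes evaluation at $v'=v+a$, and a dot denotes the derivative of a function of one variable. We put $\bar\vp=(\vp+\vp')/2$. The norm of $L^2$ is $\|\cdot\|$. In Sections \ref{op} and \ref{loc}, constants depend only on $s$ unless stated otherwise.

\subsection{Plan of the article}
Section \ref{op} collects estimates of the collision operator and two quoted theorems. Section \ref{loc} gives local well-posedness. Sections \ref{mom}, \ref{pt} and \ref{reg} contain the a priori estimates. Theorem \ref{main} is proved in Section \ref{glob}.

\section{Collision operator estimate}\label{op}

\subsection{Kernel bounds}
Let $0\le f\le1$ decay at least like $\jv^{-5}$. Define
\[
A=A(v,v')=\frac1{|a|^{3+2s}}\int_{b\perp a}m\,f_*(1-f_*')\,db,\qquad A'=A(v',v)=\frac1{|a|^{3+2s}}\int_{b\perp a}m\,f_*'(1-f_*)\,db .
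\]
Then
\begin{equation}\label{flux}
Q_I(f)=\int_{|a|\in I}\big[A'f'(1-f)-Af(1-f')\big]\,da,
\end{equation}
and
\begin{equation}\label{ptw}
f\le H\jv^{-5}\quad\Longrightarrow\quad A+A'\les H|a|^{-3-2s}.
\end{equation}
The measure $d\Sigma\,dv$ is invariant under the exchange $v\leftrightarrow v'$, $v_*\leftrightarrow v_*'$, and under the exchange $v\leftrightarrow v_*'$, $v'\leftrightarrow v_*$. In particular $Q_{[\eps,\infty)}$ conserves mass, momentum and energy.

We parametrize $d\Sigma$ by the position $v+z$ of one partner. Let $r=|a|\in(0,|z|)$, and let $e_\vartheta$ run over the unit circle orthogonal to $z$. Taking $z=b$ for $j=1$ and $z=a+b$ for $j=2$, we have $a=a_j$ and
\begin{equation}\label{par}
d\Sigma=m_j\,\frac{dr}{r^{1+2s}}\,d\vartheta\,\frac{dz}{|z|},
\end{equation}
where
\[
a_1=re_\vartheta,\quad m_1=m\Big(\frac r{|z|}\Big),\qquad a_2=\frac{r^2}{|z|^2}z+r\sqrt{1-\frac{r^2}{|z|^2}}\,e_\vartheta,\quad m_2=m\Big(\frac r{\sqrt{|z|^2-r^2}}\Big).
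\]
For $j=2$ this uses that $a$ lies on the sphere with diameter $[0,z]$, whose area element is $r\,dr\,d\vartheta$. Since $m$ is Lipschitz,
\begin{equation}\label{cmp}
|m_1-m_2|\les r^2/|z|^2,\qquad |a_1-a_2|\les r^2/|z| .
\end{equation}
Set $\nu_j(v)=\int f(v+z)|z|^{\gamma+j}dz$ for $j=0,1,2$. Because $f\le1$ and $-3<\gamma+j<0$,
\begin{equation}\label{nu}
\nu_j\les\ell^{3+\gamma+j}+\ell^{\gamma+j}\rho\qquad\text{for every }\ell>0 .
\end{equation}
The next lemma contains a form of the cancellation lemma of \cite{ADVW}.

\begin{lem}\label{kernel}
For every $\eps>0$ and every interval $I\subset[\eps,\infty)$,
\begin{gather}
\int(A+A')|a|^2da\les\nu_2,\qquad \int_{|a|\ge\eps}(A+A')\,da\les\eps^{-2s}\int_{|z|\ge\eps}\frac{f(v+z)}{|z|}\,dz,\label{k1}\\
\Big|\int_{|a|\in I}(A'-A)\,da\Big|\les\nu_0,\qquad \Big|\int_{|a|\in I}(A'-A)(\vp'-\vp)\,da\Big|\les\nu_1\sup_{|u-v|\le\sup I}|\nabla\vp(u)| .\label{k2}
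\end{gather}
\end{lem}

\begin{proof}
The integrand of $A+A'$ is at most $f_*+f_*'$, and that of $A'-A$ is $f_*'-f_*$. Use \eqref{par} with $j=1$ for $f_*'$ and with $j=2$ for $f_*$. This gives \eqref{k1} at once. For \eqref{k2}, subtract the two expressions and use \eqref{cmp}.
\end{proof}

\subsection{An entropy identity}
Let $\eta\in C^1([0,1])$ be convex, with $\dot\eta$ absolutely continuous. Choose $\Gamma$ with $\dot\Gamma(u)=u(1-u)\ddot\eta(u)$, and put $\Pi(u)=u(1-u)\dot\eta(u)-\Gamma(u)$. Then $\dot\Pi=(1-2u)\dot\eta$. For $\xi,\zeta\in[0,1]$ define
\[
\mathsf d(\xi,\zeta)=\int_\xi^\zeta\big[u(1-u)-\xi(1-\zeta)\big]\ddot\eta(u)\,du,\qquad \mathsf r(\xi,\zeta)=\frac{\xi-\zeta}2\big[\xi\dot\eta(\xi)+(1-\zeta)\dot\eta(\zeta)\big].
\]
For $u$ between $\xi$ and $\zeta$, the bracket in $\mathsf d$ equals $(u-\xi)(1-\zeta)+u(\zeta-u)$, so it has the sign of $\zeta-\xi$. Its integral is $\frac12(\xi-\zeta)^2+\frac13(\xi-\zeta)^3$. Hence
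\begin{equation}\label{d}
\mathsf d(\xi,\zeta)\ge\tfrac16(\xi-\zeta)^2\inf_{[\xi,\zeta]}\ddot\eta .
\end{equation}
For a bounded integrable weight $\vp\ge0$, an interval $I\subset[\eps,\infty)$ and a function $g$ with values in $[0,1]$, set
\[
W(g)=\iint_{|a|\in I}A\,g(1-g')\big[\vp'\dot\eta(g')-\vp\dot\eta(g)\big]\,da\,dv .
\]
Here $A$ is always built from $f$. By \eqref{flux}, $\int\vp\dot\eta(f)Q_I(f)\,dv=W(f)$.

\begin{lem}\label{identity}
With all integrals in $a$ taken over $|a|\in I$,
\begin{multline*}
W(g)=\int\vp\,\Gamma(g)\int(A'-A)\,da\,dv-\frac12\int\Pi(g)\int(A'-A)(\vp'-\vp)\,da\,dv\\
+\iint A\big[(\vp'-\vp)\,\mathsf r(g,g')-\bar\vp\,\mathsf d(g,g')\big]\,da\,dv .
\end{multline*}
If $\eta$ is a positive multiple of $(u-\kappa)_+^2$, then $W(f)\le W(\max(f,\kappa))$. If it is a positive multiple of $(\kappa-u)_+^2$, then $W(f)\le W(\min(f,\kappa))$.
\end{lem}

\begin{proof}
We have $\xi(1-\zeta)[\dot\eta(\zeta)-\dot\eta(\xi)]=\Gamma(\zeta)-\Gamma(\xi)-\mathsf d$. Therefore
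\[
\xi(1-\zeta)\big[\vp'\dot\eta(\zeta)-\vp\dot\eta(\xi)\big]=\vp'\Gamma(\zeta)-\vp\Gamma(\xi)+(\vp'-\vp)\Big[\frac{\Pi(\xi)+\Pi(\zeta)}2+\mathsf r\Big]-\bar\vp\,\mathsf d .
\]
Multiply by $A$, integrate, and exchange $v$ and $v'$ in the terms containing $\Gamma(\zeta)$ and $\Pi(\zeta)$. This proves the identity.

Let $\eta=(u-\kappa)_+^2$. If $\xi<\kappa$, the left side of the last display is $\xi(1-\zeta)\vp'\dot\eta(\zeta)$, which increases when $\xi$ is raised to $\kappa$. If $\zeta<\kappa$, it is $-\xi(1-\zeta)\vp\dot\eta(\xi)$, which increases when $\zeta$ is raised to $\kappa$. The other case is the same.
\end{proof}

The inequalities we draw from this lemma are uniform in $\eps$. For a solution they pass to the limit $\eps\to0$, by Fatou's lemma for the dissipation. We take this limit without further comment. We also use $(\vp'-\vp)^2\le4\bar\vp(\sqrt{\vp'}-\sqrt\vp)^2$.

\subsection{Lower bound of the jump rate}
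Put $\varrho=\int f\jv^{-2}dv$.

\begin{lem}\label{rate}
Let $R\ge1$, $|v|\le2R$, $0<\eps\le1$ and $0<c_0\le1/2$. Let $e$ be the measure of $\{u:|u|\ge|v|,\ f(u)>1-c_0\}$. Then $\mathcal A=\int_{\eps/2<|a|<\eps}(A+A')\,da$ satisfies
\[
\varrho\les R^3\big(c_0^{-1}\eps^{2s-1}\mathcal A+e^{1/3}+\eps^3\big).
\]
\end{lem}

\begin{proof}
Let $\omega(z)=\eps^{2s-2}\int_{\eps/2}^\eps m_2\,r^{1-2s}dr$, with $m_2=0$ for $r\ge|z|$. Then $0\le\omega\le1$, $\omega=0$ for $|z|\le\eps/2$, and $\omega\gtrsim1$ for $|z|\ge3\eps$. Below, $f$ is evaluated at $v+z$. Put
\[
\mathcal I=\int_{|v+z|<|v|}\frac{f\omega}{|z|}\,dz,\qquad \mathcal O=\int_{|v+z|\ge|v|}\frac{f\omega}{|z|^2}\,dz .
\]
For $\xi,\zeta\in[0,1]$ we have $\xi(1-\zeta)+\zeta(1-\xi)\ge\xi(1-\xi)$. So \eqref{par} gives
\[
\mathcal A\gtrsim\eps^{-2s}\int\frac{f(1-f)\omega}{|z|}\,dz\gtrsim\eps^{1-2s}\int\frac{f(1-f)\omega}{|z|^2}\,dz .
\]
A set of measure $e$ contributes $O(e^{1/3})$ to $\mathcal O$. Hence $\mathcal O\les c_0^{-1}\eps^{2s-1}\mathcal A+e^{1/3}$.

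If $v=0$, then $\mathcal I=0$. Otherwise let $\hat v=v/|v|$. The mean of $a_1$ over $\vartheta$ is $0$, and that of $a_2$ is $r^2z/|z|^2$. Thus
\[
\eps\mathcal A\ge\int_{\eps/2<|a|<\eps}(A'-A)\,a\cdot\hat v\,da=-2\pi\eps^{2-2s}\int f\omega\,\frac{z\cdot\hat v}{|z|^3}\,dz .
\]
If $|v+z|<|v|$, then $-z\cdot\hat v\ge|z|^2/(4R)$. Therefore $\mathcal I\les R(\eps^{2s-1}\mathcal A+\mathcal O)$. Finally, $R^{-2}\varrho\les\int f\langle z\rangle^{-2}dz\les\mathcal I+\mathcal O+\eps^3$.
\end{proof}

\subsection{Two quoted theorems}

\begin{thm}[Serre \cite{Se}]\label{serre}
Let $\mathsf T$ be an integrable, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\R^4$. If its row-wise divergence is a finite measure, then $\int(\det\mathsf T)^{1/3}\les\|\operatorname{Div}\mathsf T\|_{\mathcal M}^{4/3}$.
\end{thm}

\begin{lem}\label{density}
Let $R\ge1$, and let $h\in C^1([0,T]\times\T^3\times\R^3)$ take values in $[0,1]$ and vanish for $|v|\ge R$. Suppose that for some $G(t,x)\ge0$,
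\[
\int\psi\,(\pa_th+v\cdot\nabla_xh)\,dv\le G\qquad\text{for }\psi=1\text{ and }\psi=2+v_i/R,\quad i=1,2,3 .
\]
Suppose also that $\sup_t\|h(t)\|_{L^1}\le M$, and that $\int_I\int G\,dx\,dt\le M$ whenever $|I|\le1/R$. Then
\[
\int_0^T\!\!\int\Big(\int h\,dv\Big)^2dx\,dt\les(1+T)R^2M^{4/3}.
\]
\end{lem}

\begin{proof}
Fix a time interval $I$ with $|I|\le1/R$. The left side of the assumed inequality has integral at least $-3M$ over $I\times\T^3$, and its positive part has integral at most $M$. So its $L^1$ norm is at most $5M$.

In the variables $(Rt,x)$ let $\mathsf T=\int h\,(1,v/R)\otimes(1,v/R)\,dv$, extended periodically in $x$. Multiply it by the indicator of $I$ and by a fixed cutoff in $x$ equal to $1$ on the unit cube. The divergence of the product has mass $O(M)$.

Write $\rho_h=\int h\,dv$. Then $\det\mathsf T=\rho_h^4\det\mathsf C$, where $\mathsf C$ is the covariance of a probability density bounded by $R^3/\rho_h$. A volume-preserving linear map makes $\mathsf C$ scalar, so $\det\mathsf C\gtrsim(\rho_h/R^3)^2$. Theorem \ref{serre} now gives $\int_I\int\rho_h^2\les RM^{4/3}$. Sum over $O((1+T)R)$ intervals.
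\end{proof}

The second theorem is the case of symmetric kernels in the H\"older estimate of \cite[Theorem 1.5]{IS1}. The cancellation hypotheses of that theorem are then trivially satisfied.

\begin{thm}[Imbert--Silvestre]\label{IS}
Let $K(t,x,v,v')$ be measurable and symmetric in $(v,v')$, with $0\le K\le\Lambda|a|^{-3-2s}1_{|a|\le1}$. Suppose that for all $(t,x)$ and all $\psi\in C_c^\infty(\R^3)$,
\[
\iint K(\psi'-\psi)^2\,da\,dv\ge\lambda\|\psi\|_{\dot H^s}^2-\Lambda\|\psi\|^2 .
\]
Let $u$ be bounded on $(-1,0]\times B_1\times\R^3$, and let it be a weak solution of $\pa_tu+v\cdot\nabla_xu=\int K(u'-u)\,da+g$ in $(-1,0]\times B_1\times B_1$. Then
\[
\|u\|_{C^{\alpha_0}((-1/2,0]\times B_{1/2}\times B_{1/2})}\le C(\|u\|_\infty+\|g\|_\infty),
\]
where $\alpha_0>0$ and $C$ depend only on $s,\lambda,\Lambda$.
\end{thm}

\section{Local well-posedness}\label{loc}

Let $w=\jv^5$. We have $Q_I(f)=\mathcal T_I(f,f,1-f,1-f)$, where
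\[
\mathcal T_I(g_1,g_2,g_3,g_4)=\int_{|a|\in I}\big[g_1'\,(g_2)_*'\,g_3\,(g_4)_*-g_1\,(g_2)_*\,g_3'\,(g_4)_*'\big]\,d\Sigma .
\]
This form commutes with translations in $x$ and $v$, so the Leibniz rule applies to it.

\subsection{Long jumps}

\begin{lem}\label{long}
Let $u\in\{v,v'\}$ and $u_*\in\{v_*,v_*'\}$. Then
\[
\Big\|w\int_{|a|\ge\eps}|g(u)|\,|h(u_*)|\,d\Sigma\Big\|_{L^2_v}\le C_\eps\|wg\|_{L^2_v}\|wh\|_{L^2_v}.
\]
\end{lem}

\begin{proof}
By \eqref{par}, $\int_{|a|\ge\eps}|h(u_*)|\,d\Sigma\le C_\eps\|h\|_{L^1}$. This settles the case $u=v$.

For $u=v'$ put $t=|a|/|b|\le1$. Since $|b|\le|v'|+|u_*|$, we have $w(v)\les w(v')+t^5w(u_*)$. Test against $\psi(v)$ and apply the Cauchy--Schwarz inequality in $d\Sigma\,dv$. The two resulting terms are bounded by the square roots of
\[
\int|wg|^2(v')|h(u_*)|\cdot\int\psi(v)^2|h(u_*)|\qquad\text{and}\qquad\int|g(v')|\,|wh|^2(u_*)\cdot\int t^{10}|g(v')|\psi(v)^2 .
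\]
The first three integrals are controlled by the first bound of this proof and the symmetries of $d\Sigma\,dv$. In the fourth, $\int_{b\perp a}mt^{10}db\les|a|^2$, so it is at most $C_\eps\|g\|_{L^1}\|\psi\|^2$. Finally, $\|g\|_{L^1}\les\|wg\|$.
\end{proof}

\subsection{Short jumps}
In this subsection $I=[\eps,1]$, and the constants do not depend on $\eps$.

\begin{lem}\label{partner}
With all norms taken in $v$,
\[
\|w\mathcal T_I(g_1,g_2,g_3,g_4)\|\les\|wg_1\|_{H^4}\|g_3\|_{C^2}\min\big\{\|wg_2\|\,\|g_4\|_{C^2},\ \|g_2\|_{C^2}\|wg_4\|\big\}.
\]
\end{lem}

\begin{proof}
Use \eqref{par} in each of the two terms so that $g_2$ is evaluated at $v+z$. The other three factors form functions $\Psi_1(a)$ and $\Psi_2(a)$ with $\Psi_1(0)=\Psi_2(0)$. Expand them to second order at $a=0$. By \eqref{cmp}, and because the means of $a_j$ over $\vartheta$ are $O(r^2/|z|)$,
\[
|\mathcal T_I(v)|\les\|g_1\|_{C^2(B_1(v))}\|g_3\|_{C^2}\|g_4\|_{C^2}\int|g_2(v+z)|\big(|z|^{-1}+|z|^\gamma\big)dz .
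\]
By Sobolev embedding, the norm of $w(v)\|g_1\|_{C^2(B_1(v))}$ in $L^2\cap L^\infty$ is $O(\|wg_1\|_{H^4})$. Use Young's inequality for $|z|\le1$, and $\|g_2\|_{L^1}$ for $|z|>1$. The roles of $g_2$ and $g_4$ may be exchanged.
\end{proof}

Call a kernel \emph{regular} if $K(x,v,v+a)=|a|^{-3-2s}\mathsf k(x,v,v+a;a)$, where $\mathsf k(x,v,v';a)$ is even in the parameter $a$ and is bounded in $C^2$ of $(x,v,v')$, uniformly in $a$. Write $K'=K(x,v',v)$ and
\[
L_Kg=\int_{|a|\in I}(K'g'-Kg)\,da .
\]

\begin{lem}\label{lin}
Let $K$ be regular, and let $\pa$ be one of the $\pa_{x_i},\pa_{v_i}$. With norms in $(x,v)$, and constants proportional to the $C^2$ bound of $\mathsf k$,
\[
\|wL_Kg\|\les\|wg\|_{H^2},\qquad\Big|\int w^2\pa g\,L_Kg\Big|\les\|wg\|_{H^1}^2,\qquad\int w^2g\,L_Kg\les\|wg\|^2\ \text{ if }K\ge0 .
\]
\end{lem}

\begin{proof}
Expand in $a$ at $v'=v$. The terms of first order are odd and integrate to zero. This gives the first estimate, and also
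\[
|K'-K|\les|a|^{-2-2s},\qquad\Big|\int_{|a|\in I}(K'-K)\,da\Big|+\Big|\int_{|a|\in I}K\Big(\frac{w'^2}{w^2}-1\Big)da\Big|\les1 .
\]
With $G=wg$ and $K\ge0$, the third estimate follows from
\[
\int w^2gL_Kg=\iint K\Big(GG'\frac{w'}w-G^2\Big)\le\frac12\iint K(G'^2-G^2)+\frac12\iint KG^2\Big(\frac{w'^2}{w^2}-1\Big).
\]

For the second, put $\bar K=(K+K')/2$. The bounds on $K'-K$ show that $L_Kg-\int\bar K(g'-g)\,da$ has weighted norm $O(\|wg\|_{H^1})$. By symmetry,
\[
\iint w^2\pa g\,\bar K(g'-g)=-\frac14\iint\bar Kw^2\,\pa(g'-g)^2-\frac12\iint\bar K(g'-g)(w'^2-w^2)(\pa g)' .
\]
Integrate the first term by parts at fixed $a$, as in Oleinik's method \cite{Ol}. Both terms are then $O(\|wg\|_{H^1}^2)$, since $|a|^{-1-2s}$ is integrable near $0$.
\end{proof}

\subsection{Existence and uniqueness}

\begin{prop}\label{local}
Let $f_0\in X$ and $0\le f_0\le1$. Then \eqref{eq} has a solution on $[0,T]$, where $T>0$ depends only on an upper bound for $\|f_0\|_X$. Solutions are unique, and they conserve mass, momentum and energy.
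\end{prop}

\begin{proof}
\emph{Step 1: Approximation.} Expand a derivative of $Q_{[\eps,\infty)}(f)$ of order at most $12$. Each product has four factors. All but the most differentiated one carry at most $6$ derivatives, so they are bounded in $C^2$. If they are not the factor $1-f$, they are also bounded in $L^\infty_x(w^{-1}H^4_v)$.

Each product contains a decaying factor at $v$ or $v'$, and another at $v_*$ or $v_*'$. These two can be chosen to include the most differentiated factor. By Lemma \ref{long}, $Q_{[\eps,\infty)}$ is a continuous polynomial map on $X$. So the equation with $Q$ replaced by $Q_{[\eps,\infty)}$ has a local solution $f_\eps$, which continues as long as its norm in $X$ is bounded.

Let $\bar f=\min(1,\max(0,f_\eps))$ and $y=f_\eps-\bar f$. Then $y\,Q_{[\eps,\infty)}(\bar f)\le0$, so Lemma \ref{long} gives $\frac d{dt}\|wy\|^2\le C\|wy\|^2$, with $C$ depending on $\eps$ and $\|f_\eps\|_X$. Hence $0\le f_\eps\le1$.

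\emph{Step 2: Uniform bound.} We drop the index $\eps$. The quantity $E=\|wf\|^2+\sum_\pa\|w\pa^{12}f\|^2$, summed over the six coordinate derivatives, is equivalent to $\|f\|_X^2$. The commutator of $\pa^{12}$ with the transport term contributes $O(E)$ to $\dot E$. The part $|a|>1$ of $Q$ is estimated as in Step 1.

Consider a term $\mathcal T_{[\eps,1]}(g_1,\dots,g_4)$ of $\pa^{12}Q_{[\eps,1]}(f)$. If the most differentiated factor is $g_2$ or $g_4$, use Lemma \ref{partner}. The same lemma bounds $\|wQ_{[\eps,1]}(f)\|$.

Otherwise the term is $L_K\pa^jf$, with a regular kernel built from the other three factors. For $j\le10$ use the first estimate of Lemma \ref{lin}, and for $j=11$ use the second. The two terms with $j=12$ add up to $L_K\pa^{12}f$ with $K=A(1-f')+A'f'\ge0$, and the third estimate applies. Altogether $\dot E\les(1+E)^{5/2}$, uniformly in $\eps$.

\emph{Step 3: The limit.} On a common time interval, a subsequence converges in $C([0,T];C^2_{loc})$, with uniform decay in $v$. By the proof of Lemma \ref{partner}, the part $|a|\le\delta$ of the collision integral is uniformly small for small $\delta$. So the limit is a solution, and it inherits the conservation laws.

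\emph{Step 4: Uniqueness.} Let $f,g$ be solutions and $y=f-g$. With $K=A(1-f')+A'g'\ge0$,
\[
Q_I(f)-Q_I(g)=L_Ky+\mathcal T_I(g,y,1-g,1-f)-\mathcal T_I(g,g,1-g,y).
\]
Lemmas \ref{long}--\ref{lin} give $\frac d{dt}\|wy\|^2\le C\|wy\|^2$.
\end{proof}

In Sections \ref{mom}--\ref{reg}, $f_0$ is as in Theorem \ref{main}, and $f$ is the maximal solution, defined on $[0,T^*)$. We fix $T_0<\infty$ and work on $[0,T]$ with $T<\min(T_0,T^*)$. Constants may depend on $f_0$ and $T_0$, \emph{but never on $T$}.

\section{Moment estimate}\label{mom}

For $V\ge8$, let $\chi$ be a smooth cutoff equal to $1$ on $V\le|v|\le2V$ and supported in $V/2\le|v|\le4V$, with $0\le\chi\le1$ and $|\nabla\chi|\les1/V$.

\begin{lem}\label{shell}
Let $1\le\ell\le V$ and $\eta(u)=u^{1+\ell/V}$. Let $\vp=\chi^2\psi$, where $\psi=1$ or $\psi=2+v_i/(4V)$. Then at every $(t,x)$,
\[
\int\vp\,\dot\eta(f)Q(f)\,dv\les V^{-1}\big(\ell^{4+\gamma}+\ell^{1+\gamma}\min(\rho,V^3)\big)\rho_{V/8}.
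\]
\end{lem}

\begin{proof}
Put $\epsilon=\ell/V$ and take $\Gamma(0)=0$. Then $0\le\Gamma(u)\le\epsilon u$ and $|\Pi(u)|\le u$. By \eqref{d},
\[
\mathsf d\ge\tfrac\epsilon6(\xi-\zeta)^2\max(\xi,\zeta)^{\epsilon-1},\qquad|\mathsf r|\le2|\xi-\zeta|\max(\xi,\zeta)^\epsilon .
\]
Young's inequality gives $(\vp'-\vp)\mathsf r-\bar\vp\,\mathsf d\les\epsilon^{-1}(\sqrt{\vp'}-\sqrt\vp)^2(\xi+\zeta)$. By Lemma \ref{identity} it remains to bound
\[
\int f\Big\{\epsilon\vp\nu_0+\Big|\int(A'-A)(\vp'-\vp)\,da\Big|+\frac1\epsilon\int(A+A')(\sqrt{\vp'}-\sqrt\vp)^2da\Big\}dv .
\]

Consider first the region $V/8\le|v|\le16V$. By Lemma \ref{kernel} and \eqref{nu}, the expression in braces is at most a constant times
\[
V^{-1}(\ell\nu_0+\nu_1+\ell^{-1}\nu_2)\les V^{-1}(\ell^{4+\gamma}+\ell^{1+\gamma}\rho).
\]
The integral of $f$ over this region is at most $\min(\rho_{V/8},CV^3)$. Since $\rho\le CV^3+\rho_{V/8}$, the contribution of the region has the required size.

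Outside this region the braces are $\les\epsilon^{-1}\int_{V/2\le|v'|\le4V}(A+A')\,da$. If $|v|<V/8$, then $|a|\ge3V/8$, and \eqref{k1} bounds this by $\epsilon^{-1}V^\gamma\rho_{V/4}$. The contribution is $\les\epsilon^{-1}V^\gamma\min(\rho,V^3)\rho_{V/4}$.

If $|v|>16V$, then $|a|\ge12V$, and \eqref{k1} bounds the contribution by $\epsilon^{-1}V^\gamma\rho\,\rho_{16V}$. Alternatively, bound $f(v)$ by $1$ and apply \eqref{k1} at the point $v'$. This gives $\epsilon^{-1}V^{3+\gamma}\rho_{8V}$.

To conclude, note that $\epsilon^{-1}V^\gamma\le V^{-1}\ell^{1+\gamma}$, because $\gamma<-2$.
\end{proof}

\begin{prop}\label{moments}
Let $M_V(t)=\int\rho_V\,dx$. For every $k$, we have $M_V(t)\le C_kV^{-k}$ for all $V\ge1$ and $t\in[0,T]$.
\end{prop}

\begin{proof}
For $k=2$ this is the conservation of energy. Put $\theta=1/(4+\gamma)\in(1/2,1)$ and $\delta=2\theta-1>0$. We assume the bound for some $k\ge2$ and prove it for $k+\delta$.

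\emph{Step 1: A space-time bound.} Apply Lemma \ref{shell} with $\ell=V/\log V$. Since $3+\gamma<1$, its right side is $\les V\rho_{V/8}$. So Lemma \ref{density} applies to $h=\chi^2\eta(f)$, with $R=4V$ and $M=CV^{-k}$.

For this $\ell$ we have $f\le e^{k+3}\eta(f)+V^{-k-3}$. Hence the density of the shell $V\le|v|\le2V$ has norm $O(V^{1-2k/3})$ in $L^2_{t,x}$. Summing over dyadic shells,
\begin{equation}\label{L2}
\|\rho_V\|_{L^2([0,T]\times\T^3)}\le CV^{1-2k/3},\qquad V\ge1 .
\end{equation}

\emph{Step 2: The gain.} Now take $\ell=V^\theta$. Since $\rho\les\ell^3+\rho_\ell$, the right side of Lemma \ref{shell} is $\les(1+\ell^{-3}\rho_\ell)\rho_{V/8}$. By \eqref{L2},
\[
\int_0^T\!\!\int\ell^{-3}\rho_\ell\,\rho_{V/8}\le CV^{-3\theta+(1+\theta)(1-2k/3)}=CV^{-k-\delta(1+k/3)} .
\]
Also $f\le2\eta(f)+2^{-V/\ell}$, and $V/\ell=V^{1-\theta}$. Integrate the equation for $\chi^2\eta(f)$ and sum over dyadic shells. For $V\ge8$ we get
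\[
M_V(t)\le CV^{-k-\delta}+C\int_0^t\sum_{j\ge0}M_{2^jV/8}(\tau)\,d\tau .
\]
For fixed $V_1$, the function $Y(t)=\sup_{V\ge1}V^k\min(V,V_1)^\delta M_V(t)$ is bounded. It satisfies $Y(t)\le C+C\int_0^tY$, with $C$ independent of $V_1$. Apply Gr\"onwall's lemma and let $V_1\to\infty$.
\end{proof}

\section{Pointwise estimate}\label{pt}

\subsection{A De Giorgi lemma for the degenerate equation}
In the next statement, measures are taken in $[0,T]\times\T^3\times\R^3$.

\begin{prop}\label{DG}
There is $N=N(s)$ with the following property. Suppose that $f\le H\jv^{-5}$, where $H\ge1$. Let $R\ge1$ and $0<\kappa\le1/2$.
\begin{enumerate}
\item[(i)] Let $1\le V<R$ and $\Lambda=(2+T_0)HR/\kappa$. Suppose that $f\le\kappa/2$ for $|v|\ge R$, and $f_0\le\kappa/2$ for $|v|\ge V-1$. If $|\{|v|>V-1,\ f>\kappa/2\}|\le\Lambda^{-N}$, then $f\le\kappa$ for $|v|\ge V$.
\item[(ii)] Let $0<c_0\le1/2$ and $\Lambda=(2+T_0)HR/c_0$. Suppose that $f\le1-c_0$, and that $f_0\ge\kappa$ for $|v|\le R+1$. If $|\{|v|<R+1,\ f<\kappa\}|\le\Lambda^{-N}$, then $f\ge\kappa/2$ for $|v|\le R$.
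\end{enumerate}
\end{prop}

\begin{proof}
In this proof $C$ and $c$ depend only on $s$. We write $\Lambda_n$ for any quantity $\Lambda^{C(n+1)}$. In the two cases, set
\begin{align*}
&\text{(i)}&F&=\{V\le|v|\le R\},&u_n&=\big(f-\kappa(1-2^{-n-1})\big)_+,\qquad c_0=\tfrac12;\\
&\text{(ii)}&F&=\{|v|\le R\},&u_n&=\kappa^{-1}\big(\tfrac\kappa2(1+2^{-n})-f\big)_+ .
\end{align*}
Let $E_n(t,x)=\{v:\operatorname{dist}(v,F)<2^{-n},\ u_n>0\}$ and $e_n=|E_n|$. These sets decrease with $n$. We have $0\le u_n\le1$, and $u_n\ge\Lambda_n^{-1}$ on $E_{n+1}$.

Put $\nu(t,x)=\sup_v(\nu_0+\nu_1+\nu_2)$. By \eqref{nu}, $\nu\les\rho^{1+\gamma/3}+\rho$. By H\"older's inequality, $\rho\les\varrho^{1/3}H^{2/3}$. Thus
\begin{equation}\label{vac}
\nu\les H\min(1,\varrho)^{c}.
\end{equation}
We show that the decreasing sequence $U_n=\iint\nu e_n\,dx\,dt$ tends to zero rapidly.

\emph{Step 1: Energy inequality.} Let $r_n=2^{-n-3}$. Choose a cutoff $\chi_n$ equal to $1$ where $\operatorname{dist}(v,F)\le5r_n$ and to $0$ where $\operatorname{dist}(v,F)\ge7r_n$, with $|\nabla\chi_n|\les2^n$. Let $\vp=\chi_n^2\psi$, where $\psi=1$ or $\psi=2+v_i/(2R)$. Define $\eta$ by $\eta(f)=u_n^2$, and let $\Gamma$ vanish where $\eta$ does.

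For the jumps $|a|\le r_n$ we use Lemma \ref{identity}, with $f$ truncated at the level defining $u_n$. In both cases $|\Gamma|+|\Pi|\les1_{u_n>0}$, and
\[
\mathsf d\ge\tfrac13(u_n'-u_n)^2,\qquad|\mathsf r|\le|u_n'-u_n|(u_n+u_n').
\]
Therefore
\[
(\vp'-\vp)\mathsf r-\bar\vp\,\mathsf d\le-\tfrac16\bar\vp(u_n'-u_n)^2+C(\sqrt{\vp'}-\sqrt\vp)^2(u_n^2+u_n'^2).
\]
After symmetrization, every error term is an integral over $v\in E_n$. By Lemma \ref{kernel} it is $O(4^n\nu e_n)$.

For the jumps $|a|>r_n$ we use \eqref{flux} directly. In case (i), $\dot\eta(f)Q_I\le2\int A'\,da$. In case (ii), $\dot\eta(f)Q_I\le2\kappa^{-1}f\int A\,da$, and $f\le\kappa$ on $E_n$. By \eqref{k1} these terms also contribute $O(4^n\nu e_n)$. Hence
\[
\int\vp\,\dot\eta(f)Q(f)\,dv\le-cD_n+C4^n\nu e_n,\qquad D_n=\iint_{|a|\le r_n}(A+A')\,\overline{\chi_n^2}\,(u_n'-u_n)^2\,da\,dv .
\]
The function $h=\chi_n^2u_n^2$ vanishes at $t=0$, and $e_{n+1}\le\Lambda_n\int h\,dv$. Integrating, and using Lemma \ref{density} with radius $2R$, we find
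\begin{equation}\label{three}
\iint D_n+\iint e_{n+1}\le\Lambda_nU_n,\qquad\iint e_{n+1}^2\le\Lambda_nU_n^{4/3}.
\end{equation}

\emph{Step 2: Three classes of points.} Let $0<\eps\le\Lambda_n^{-1}$, with a sufficiently large constant in $\Lambda_n$. In particular $\eps\le r_{n+1}$. We split the integral defining $U_{n+2}$ into three parts.

The points $(t,x)$ with $\varrho\le\eps^{s-1/2}$ contribute at most $\Lambda_n\eps^cU_n$, by \eqref{vac} and \eqref{three}. The points with $e_{n+1}>\eps^5$ contribute at most $\Lambda_n\eps^{-5}U_n^{4/3}$.

At any other point, apply Lemma \ref{rate} with $v\in E_{n+2}$. In case (i), the set $\{u:|u|\ge|v|,\ f(u)>1/2\}$ lies in $E_{n+1}$, so $e\le\eps^5$. In case (ii), $e=0$. The terms $e^{1/3}+\eps^3$ can therefore be absorbed, and $\mathcal A\ge\Lambda^{-C}\eps^{1/2-s}$.

By \eqref{ptw}, the jumps of this size that land in $E_{n+1}$ have rate $\les H\eps^{2-2s}$, which is at most $\mathcal A/2$. For the other jumps $u_{n+1}'=0$ and $\chi_{n+1}=\chi_{n+1}'=1$. Consequently
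\[
D_{n+1}\ge\Lambda_n^{-1}\eps^{1/2-s}e_{n+2}.
\]
By \eqref{three}, these points contribute at most $\Lambda_n\eps^{s-1/2}U_n$.

\emph{Step 3: Iteration.} Since $s>1/2$, we have proved
\[
U_{n+2}\le\Lambda_n\big(\eps^cU_n+\eps^{-5}U_n^{4/3}\big).
\]
After enlarging $\Lambda_n$, this holds for all $\eps\in(0,1]$, because $U_{n+2}\le U_n$. By hypothesis $U_0\les H\Lambda^{-N}$. Taking $\eps=U_n^{1/30}$ gives $U_{n+2}\le\Lambda_nU_n^{1+c}$.

If $N$ is large, $U_n$ therefore decays doubly exponentially. By \eqref{three}, $\iint e_n\to0$. The claims follow by continuity of $f$.
\end{proof}

\subsection{Upper and lower bounds}

\begin{prop}\label{bounds}
There are positive constants $C_k$, $c_0$, $c_R$ such that on $[0,T]$, for all $k$ and $R$,
\[
f\le C_k\jv^{-k},\qquad f\le1-c_0,\qquad f\ge c_R\ \text{ for }|v|\le R .
\]
\end{prop}

\begin{proof}
\emph{Decay.} Let $H=\max(1,\sup\jv^5f)$, which is finite since $T<T^*$. Fix $k\ge5$. For $V\ge\max(2,H^{1/10})$ put $\kappa=V^{-k}$ and $R=2V^{2+k/5}$. Then $f\le\kappa/2$ for $|v|\ge R$, and $\Lambda\le CV^{4k}$.

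By Proposition \ref{moments} and Chebyshev's inequality, the measure in Proposition \ref{DG}(i) decays faster than any power of $V$. So there is $V_k$, independent of $H$ and $T$, such that
\[
f\le V^{-k}\ \text{ for }|v|\ge V,\qquad\text{whenever }V\ge\max(V_k,H^{1/10}).
\]
For $k=5$ this gives $H\le C\max(V_5^5,H^{1/2})$. Hence $H\le C$, and the decay follows for every $k$. In particular the $\nu_j$ are bounded.

\emph{No saturation.} The integrand in \eqref{flux} equals
\[
\big[A'(1-f)+Af\big](f'-f)+(A'-A)f(1-f).
\]
At a maximum point of $f(t)$, \eqref{k2} therefore gives $\pa_tf\le C(1-f)$. So $1-f\ge e^{-Ct}(1-\max f_0)$.

\emph{No vacuum.} For $0<\kappa\le1/4$ let $\eta(u)=\log\frac{1+\kappa}{u+\kappa}$ and $\Gamma(1)=0$. Then $|\Gamma|\le\eta$, $|\Pi|\le1+\eta$, and $|\mathsf r|\le|t-1|$, where $t=\frac{\xi+\kappa}{\zeta+\kappa}$.

If $t\le2$, then \eqref{d} gives $\mathsf d\gtrsim\mathsf r^2$. If $t>2$, then $\zeta<1/2$, and
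\[
\mathsf d\ge\frac12\int_\zeta^\xi\frac{\xi-u}{(u+\kappa)^2}\,du=\frac12(t-1-\log t)\gtrsim|\mathsf r| .
\]
Thus $|\mathsf r|\les\sqrt{\mathsf d}+\mathsf d$ in all cases.

Take $\vp=e^{-\jv}$ and a small constant $r_0$. For $|a|\le r_0$ we get $(\vp'-\vp)\mathsf r-\bar\vp\,\mathsf d\les\bar\vp|a|^2$. For the longer jumps, $\dot\eta(f)Q_I\le\int_{|a|>r_0}A\,da\le C$. Lemmas \ref{kernel} and \ref{identity} now give
\[
\frac d{dt}\iint\vp\,\eta(f)\le C+C\iint\vp\,\eta(f),
\]
with $C$ independent of $\kappa$. Since $f_0>0$, dominated convergence shows that $\iint\vp\,\eta(f_0)=o(\log\frac1\kappa)$ as $\kappa\to0$. On $\{f<\kappa\}$ we have $\eta(f)\ge\log\frac1{2\kappa}$. So the measure in Proposition \ref{DG}(ii) tends to $0$ with $\kappa$, uniformly in $T$. There $\Lambda$ does not depend on $\kappa$, so the proposition applies for small $\kappa$.
\end{proof}

\section{Regularity estimate}\label{reg}

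\subsection{The antisymmetric kernel}
Put
\[
S=\frac{A+A'}2,\qquad D_g=|a|^{-3-2s}\int_{b\perp a}m\,(g_*'-g_*)\,db .
\]
By \eqref{flux}, $Q(f)=\int\mathcal F\,da$, where
\begin{equation}\label{F}
\mathcal F=S\,(f'-f)+D_f\Big(\frac{f+f'}2-ff'\Big).
\end{equation}
Write $\hat a=a/|a|$. By Proposition \ref{bounds}, $S\le C|a|^{-3-2s}$ for all $a$. For $|a|\le1/4$ we have more precisely
\begin{equation}\label{S}
c\,1_{|v\cdot\hat a|\le1/2}\le|a|^{3+2s}S\le C\langle v\cdot\hat a\rangle^{-5}.
\end{equation}
Indeed, the plane $v+a^\perp$ lies at distance $|v\cdot\hat a|$ from the origin. If this distance is at most $1/2$, the plane meets $B_1$ in area at least $3\pi/4$. The points with $|b|<2|a|$ occupy area at most $\pi/4$, and $m\ge1/4$ at the others.

\begin{lem}\label{radon}
If $|g|\le\jv^{-5}$, then $|D_g|\les|a|^{-3-2s}$. Moreover, for all $v_0$ and $0<r\le1$,
\[
\fint_{B_r(v_0)}\int_{|a|\le r}D_g^2\,|a|^{3+2s}\,da\,dv\les r^{1-2s}.
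\]
\end{lem}

\begin{proof}
The first bound is clear. Let $\mathcal Rg(\omega,\tau)$ be the integral of $g$ over the plane $\{u\cdot\omega=\tau\}$. Since $|m-1|\le2|a|/|b|$,
\[
|a|^{3+2s}D_g=\mathcal Rg(\hat a,v\cdot\hat a)-\mathcal Rg(\hat a,v\cdot\hat a+|a|)+O(|a|).
\]
The difference depends on $v$ only through $v\cdot\hat a$. In three dimensions, Plancherel's theorem gives $\|\pa_\tau\mathcal Rg\|_{L^2(\mathbb S^2\times\R)}=c\|g\|$. So the mean square of the difference over $v\in B_r(v_0)$ and $\hat a\in\mathbb S^2$ is $O(|a|^2/r)$. Integrate in $|a|$.
\end{proof}

\subsection{A linear H\"older estimate}
We regard functions of $x$ as periodic on $\R^3$. For $z_0=(t_0,x_0,v_0)$ with $t_0\in[0,T]$, let
\[
\mathcal C_r(z_0)=\{t_0-r^{2s}<t\le t_0,\ |x-x_0-(t-t_0)v_0|<r^{1+2s},\ |v-v_0|<r\}.
\]
For a function $J(t,x,v,v')$ and $0<\beta\le1$, define the Morrey norm
\[
[J]_{\beta,N}^2=\sup_{z_0}\ \sup_{r\le(2\langle v_0\rangle)^{-N}}\langle v_0\rangle^{-N}r^{2s-\beta}\fint_{\mathcal C_r(z_0)}1_{t\ge0}\int_{|a|\le r}J^2|a|^{3+2s}\,da .
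\]
For a function $u$ put $\mathsf Ju=|a|^{-3-2s}(u'-u)$. If $J$ is antisymmetric in $(v,v')$, then $\int J\,da$ is understood as the distribution $\psi\mapsto-\frac12\iint J(\psi'-\psi)$.

\begin{prop}\label{holder}
Let $u$ be continuous and locally in $L^2_{t,x}H^s_v$. Suppose that on $[0,T]$ it solves
\[
\pa_tu+v\cdot\nabla_xu=\int\big[S(u'-u)+J\big]da,
\]
where $J$ is antisymmetric, and that
\[
|u|\le1,\qquad|\nabla_{x,v}u(0)|\le1,\qquad|J|\le|a|^{-3-2s},\qquad[J]_{\beta,N}\le1 .
\]
Then there are $\alpha>0$, $N_1$ and $C$, depending only on $\beta$, $N$, $s$ and the constants in Proposition \ref{bounds}, such that
\[
|u(z)-u(z_1)|\le C\jv^{N_1}|z-z_1|^\alpha\ \text{ for }|z-z_1|\le1,\qquad[\mathsf Ju]_{\alpha,N_1}\le C .
\]
\end{prop}

\begin{proof}
Extend $f$ and $u$ to $-1\le t<0$ by free transport, and put $J=-S(u'-u)$ there. For $t<0$ we have $|u'-u|\les\min(1,|a|)$. So the equation, the bounds \eqref{S} and the bounds on $J$ persist, up to constants.

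Fix $z_0$ and let $V=\max(1,|v_0|)$. We write $P$ for any quantity $CV^C$. Let $r\le(2V)^{-C}$ with $C$ large, and put $L=\log^2(1/r)$.

\emph{Step 1: Change of variables.} We use the change of variables of \cite{IS2}. Let $\Theta$ be the linear map that divides the component along $v_0$ by $V$ and fixes $v_0^\perp$. Set
\[
t=t_0+Vr^{2s}\tilde t,\qquad x=x_0+(t-t_0)v_0+Vr^{1+2s}\Theta\tilde x,\qquad v=v_0+r\Theta\tilde v .
\]
The equation keeps its form, with $\tilde S=r^{3+2s}S$ and $\tilde J=r^{3+2s}J$. We work in the box $\mathcal B=(-2,0]\times B_{4L}\times B_{2L}$, on which $|v-v_0|\le1/4$.

Split $\tilde a$ into its components along and across $v_0$. Then
\[
|\Theta\tilde a|\le|\tilde a|\le\langle v_0\cdot\hat a\rangle|\Theta\tilde a|,\qquad|v_0\cdot\hat a|\le|\tilde a_\parallel|/|\tilde a_\perp| .
\]
So for $|\tilde a|\le1$, \eqref{S} gives
\begin{equation}\label{cone}
c\,1_{8|\tilde a_\parallel|\le|\tilde a_\perp|}\le|\tilde a|^{3+2s}\tilde S\le C,
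\end{equation}
with constants independent of $z_0$ and $r$.

The jumps $|\tilde a|>1$ have $|a|\ge r/V$. They produce a source $g$ with $|g|\le P$. The image of $\mathcal B$ lies in $\mathcal C_{CLVr}(z_0)$ and fills a fraction at least $(CLV)^{-C}$ of it. Hence
\begin{equation}\label{small}
\int_{\mathcal B}\int_{|\tilde a|\le1}\tilde J^2|\tilde a|^{3+2s}\,d\tilde a\le Pr^{\beta/2}.
\end{equation}

We now drop the tildes. For pairs $(v,v')$ not both in $\mathcal B$, we redefine $S$ as $|a|^{-3-2s}$. By \eqref{cone} and Plancherel's theorem, $S1_{|a|\le1}$ satisfies the hypotheses of Theorem \ref{IS}, with uniform constants.

\emph{Step 2: Energy inequality.} Suppose that $y$ is locally in $L^2_{t,x}H^s_v$ and solves
\[
\pa_ty+v\cdot\nabla_xy=\int_{|a|\le1}[S(y'-y)+J]\,da+g_1
\]
in the part of $\mathcal B$ where $|v|<2L-1$. Let $0\le\chi\le1$ be Lipschitz and supported in $\{|x|\le3L,\ |v|\le L\}$. Test the equation with $\chi^2y$, which is justified by mollifying in $x$. Use the identities
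\begin{gather*}
(y'-y)(\chi'^2y'-\chi^2y)=(\chi'y'-\chi y)^2-yy'(\chi'-\chi)^2,\\
\chi'^2y'-\chi^2y=\chi'(\chi'y'-\chi y)+\chi y(\chi'-\chi).
\end{gather*}
With the coercivity of $S$ and Young's inequality we obtain
\begin{multline}\label{energy}
\frac d{dt}\|\chi y\|^2+c\|\chi y\|_{L^2_x\dot H^s_v}^2\le C\|\chi y\|^2+C\int y^2\int_{|a|\le1}\frac{(\chi'-\chi)^2}{|a|^{3+2s}}\,da\\
+C\int_{B_{4L}\times B_{2L}}\int_{|a|\le1}J^2|a|^{3+2s}\,da+2\int\chi|y|\big(|g_1|+|y|\,|\pa_t\chi+v\cdot\nabla_x\chi|\big).
\end{multline}

\emph{Step 3: Comparison.} Let $u_1\in C_tL^2_{x,v}\cap L^2_{t,x}H^s_v$ be the solution on $(-2,0]\times\R^6$ of the linear problem
\[
\pa_tu_1+v\cdot\nabla_xu_1=\int_{|a|\le1}S(u_1'-u_1)\,da+g1_{\mathcal B},\qquad u_1(-2)=u(-2)1_{B_{4L}\times B_{2L}} .
\]
It exists by the standard variational theory. The maximum principle gives $|u_1|\le P$. By Theorem \ref{IS}, its $C^{\alpha_0}$ norm near the origin is at most $P$.

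Apply \eqref{energy} to $y=u-u_1$, with $g_1=0$ and
\[
\chi=\big(e^{-\jv-\langle x-tv\rangle}-e^{-L}\big)_+ .
\]
This $\chi$ is constant along free transport, and $|\chi'-\chi|\les|a|(\chi+e^{-L})$ for $|a|\le1$. Also $\chi y=0$ at $t=-2$. Gr\"onwall's lemma and \eqref{small} give
\[
\|y\|_{L^2(\mathcal C_1(0))}^2\le P\big(r^{\beta/2}+L^6e^{-2L}\big)\le Pr^{\beta/2}.
\]
So for $0<\lambda\le1/2$,
\[
\fint_{\mathcal C_\lambda(0)}|u-u_1(0)|\le P\big(\lambda^{\alpha_0}+\lambda^{-C}r^{\beta/4}\big).
\]
Take for $\lambda$ a small power of $r$. In the original variables, $\mathcal C_\lambda(0)$ contains $\mathcal C_{\lambda r/V}(z_0)$, with volume ratio at most $P$. Thus, for some $\alpha_1>0$,
\[
\inf_{c\in\R}\fint_{\mathcal C_\delta(z_0)}|u-c|\le P\delta^{\alpha_1}.
\]
This holds for all $0<\delta\le1$, since for $\delta\ge P^{-1}$ it is trivial after enlarging $P$.

Summing over dyadic radii, we find that $u(z_0)$ differs from the mean of $u$ over $\mathcal C_\delta(z_0)$ by at most $P\delta^{\alpha_1}$. The means over $\mathcal C_\delta(z_0)$ and $\mathcal C_\delta(z_1)$ differ by at most $P\delta^{-3}|z_0-z_1|$. The choice $\delta=|z_0-z_1|^{1/4}$ proves the H\"older estimate. It extends to $t<0$ by the bound on $\nabla u(0)$.

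\emph{Step 4: The Morrey bound.} Return to the rescaled variables and apply \eqref{energy} to $y=u-u(z_0)$, with $g_1=g$. Take for $\chi$ a fixed cutoff that vanishes near $t=-2$ and equals $1$ on $(-1,0]\times B_1\times B_2$. By Step 3, $|y|\le Pr^\alpha$ within distance $1$ of its support. Hence
\[
\int_{\mathcal C_1(0)}\int_{|a|\le1}\frac{(u'-u)^2}{|a|^{3+2s}}\,da\le P\big(r^\alpha+r^{\beta/2}\big).
\]
In the original variables this is the required bound on $\mathcal C_{r/V}(z_0)$, after decreasing $\alpha$.
\end{proof}

\subsection{Higher derivatives}
Let $Z_i=\pa_{x_i}$ and $Z_{3+i}=t\pa_{x_i}+\pa_{v_i}$ for $i=1,2,3$. These fields commute with each other and with the transport operator. Let $\tau_h$ be the translation generated by one of them, and put $\delta_h=\tau_h-1$, for $|h|\le1$. The map $\tau_h$ preserves the form of \eqref{F}, and it sends the cylinders $\mathcal C_r$ to cylinders of the same radius.

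Let $\mathcal G$ be the class of continuous functions $g$ for which there are $\sigma,\beta>0$ and $N$ such that, for every $k$ and each of the six directions,
\[
|g|\le C_k\jv^{-k},\qquad|\delta_hg|\le C_k|h|^\sigma\jv^{-k},\qquad[\mathsf Jg]_{\beta,N}\le C .
\]
As always, the constants must be independent of $T$.

\begin{prop}\label{smooth}
For every multi-index $\mu$, we have $Z^\mu f\in\mathcal G$.
\end{prop}

\begin{proof}
By \eqref{F} and Lemma \ref{radon}, Proposition \ref{holder} applies to a constant multiple of $f$, with $\beta=1$. We take the geometric mean of the H\"older bound and the decay bound. This replaces the factor $\jv^{N_1}$ by any negative power of $\jv$, at the cost of halving the exponent. So $f\in\mathcal G$.

Suppose that for all $|\mu|\le n$ we have $Z^\mu f\in\mathcal G$, and that $Z^\mu f$ solves $(\pa_t+v\cdot\nabla_x)Z^\mu f=\int Z^\mu\mathcal F\,da$. Fix a direction $Z_i$. Suppose that for some $\sigma\in(0,1]$,
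\begin{equation}\label{sigma}
|\delta_hZ^\mu f|\le C_k|h|^\sigma\jv^{-k}\qquad\text{for all }k\text{ and all }|\mu|=n .
\end{equation}
For $|\mu|=n$ put $u_h=|h|^{-\sigma}\delta_hZ^\mu f$. The Leibniz rule applied to \eqref{F} gives
\[
|h|^{-\sigma}\delta_hZ^\mu\mathcal F=S(u_h'-u_h)+J,
\]
where $J$ is antisymmetric. Moreover $|h|^\sigma J$ is a finite sum of terms of three kinds.

\begin{enumerate}
\item The difference $\delta_h$ falls on a factor inside the plane integral that defines $S$. The term is $O(|h|^\sigma)\,\mathsf J(\tau_hZ^{\mu'}f)$, with $|\mu'|\le n$.
\item It falls on $f'-f$, together with fewer than $n$ derivatives. The term is $O(1)\,\mathsf J(\delta_hZ^{\mu'}f)$, with $|\mu'|<n$. Here $\delta_hZ^{\mu'}f=\int_0^h\tau_\lambda Z_iZ^{\mu'}f\,d\lambda$.
\item The term is $D_g$ times a bounded function. Either $\jv^5g$ or the bounded function is $O(|h|^\sigma)$, and the other is $O(1)$.
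\end{enumerate}

By the induction hypothesis and Lemma \ref{radon}, $|J|\le C|a|^{-3-2s}$ and $[J]_{\beta,N}\le C$. Here $\beta$ and $N$ depend neither on $h$ nor on $\sigma$. The gradient of $u_h(0)$ is bounded, because $f_0\in\mathcal S$.

So Proposition \ref{holder} applies to $u_h$, uniformly in $h$, with an exponent $\alpha$ independent of $\sigma$. Taking the geometric mean with the decay of $u_h$, we get
\[
|\delta_h^2Z^\mu f|\le C_k|h|^{\sigma+\alpha/2}\jv^{-k}.
\]
Now iterate the identity $\delta_h=\frac12\delta_{2h}-\frac12\delta_h^2$ until the increment has size comparable to $1$, as in \cite[Lemma 5.6]{CC}. This gives \eqref{sigma} with $\sigma$ replaced by $\min(1,\sigma+\alpha/4)$.

After finitely many steps $\sigma=1$. The difference quotients $u_h$ are then locally equicontinuous and satisfy the bounds defining $\mathcal G$ uniformly in $h$. Let $h\to0$. The Arzel\`a--Ascoli theorem and Fatou's lemma give $Z_iZ^\mu f\in\mathcal G$. The fluxes converge pointwise and are bounded in the Morrey norm, so the equation passes to the limit. This completes the induction.
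\end{proof}

\section{Global well-posedness}\label{glob}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be the maximal solution given by Proposition \ref{local}, and fix $T_0<\infty$. We have $\pa_{v_i}=Z_{3+i}-tZ_i$. So Proposition \ref{smooth} bounds every seminorm of $f(t)$ in $\mathcal S$, uniformly for $t<\min(T_0,T^*)$.

In particular $\|f(t)\|_X$ is bounded there. The existence time in Proposition \ref{local} depends only on this norm, so $T^*>T_0$. Since $T_0$ is arbitrary, $T^*=\infty$.

Uniqueness and the conservation laws are part of Proposition \ref{local}. The inequalities $0<f<1$ follow from Proposition \ref{bounds}.

Finally, Lemmas \ref{long} and \ref{partner} hold, with the same proofs, for every weight $\jv^k$ with $k\ge5$. Hence $Q$ is a continuous polynomial map on $\mathcal S$. The equation then shows inductively that $f\in C^\infty([0,\infty);\mathcal S)$.
\end{proof}

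\end{document}
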